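\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Conc}{Con_c}
\DeclareMathOperator{\lev}{lev}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\setm}[2]{\{\,#1\mid#2\,\}}
\newcommand{\vv}[1]{\langle#1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\zu}{$\set{0,1}$}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem*{GLW}{The Gr\"atzer--Lakser--Wehrung Theorem}
\newtheorem*{Dilworth}{Dilworth's Theorem}
\newtheorem*{Harding}{Harding's Theorem}

\theoremstyle{definition}
\newtheorem{problem}{Problem}

\numberwithin{equation}{section}

\begin{document}

\title[Uniquely complemented lattices]{Completeness and congruences of uniquely complemented lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 06C15, 06B23, Secondary: 06B10}
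\keywords{Uniquely complemented, complete lattice, congruence, congruence-preserving extension, MacNeille completion}

\begin{abstract}
It is an old question whether every complete, uniquely complemented lattice is distributive. We show that the answer is no: every lattice embeds, with all its existing nonempty joins and meets, into a simple, complete, uniquely complemented lattice. The same tools give two results on congruences:
\begin{enumerate}
\item Every lattice with finitely many congruences has a uniquely complemented congruence-preserving extension.
\item A distributive algebraic lattice with countably many compact elements is the congruence lattice of a uniquely complemented lattice if and only if its unit is compact.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Two lines of research in lattice theory go back to R.P. Dilworth (see G. Gr\"atzer \cite{Gr07}). The first asks which lattices are congruence lattices of lattices, and what further properties the representing lattice may have. For relative complements, G. Gr\"atzer, H. Lakser, and F. Wehrung \cite{GLW} obtained the following answers. A lattice is \emph{congruence-finite} if it has finitely many congruences.

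\begin{GLW}\hfill
\begin{enumerate}
\item A congruence-finite lattice always has a relatively complemented congruence-preserving extension.
\item A distributive algebraic lattice with at most $\aleph_1$ compact elements is always the congruence lattice of a locally finite, relatively complemented lattice with zero.
\end{enumerate}
\end{GLW}

By F. Wehrung \cite{We07} and P. R\r u\v zi\v cka \cite{Ru08}, the cardinal $\aleph_1$ cannot be raised, even if no complements are required.

The second line concerns \emph{uniquely complemented} lattices, the bounded lattices in which each element has exactly one complement. They were expected to be distributive until Dilworth \cite{Di45} proved:

\begin{Dilworth}
Every lattice is a sublattice of a uniquely complemented lattice.
\end{Dilworth}

Call a bounded lattice \emph{at most uniquely complemented} if no element has two complements. C.C. Chen and G. Gr\"atzer \cite{CG69} showed that such a lattice is even a \zu-sublattice of a uniquely complemented lattice.

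The main question left by these results is whether a \emph{complete} uniquely complemented lattice must be distributive; see V.N. Sali\u\i\ \cite{Sa88} and \cite{Gr07}. It must be if it is also atomic (G. Birkhoff and M. Ward \cite{BW39}) or algebraic (see \cite{Sa88}). One cannot simply complete an incomplete example, since the MacNeille completion may destroy unique complementation (J. Harding \cite{Ha94}). The closest result known to us is in J. Harding \cite{Ha08}:

\begin{Harding}
Let $\kappa$ be an infinite cardinal. Every complete, at most uniquely complemented lattice embeds, with all its joins and meets, into a $\kappa$-complete uniquely complemented lattice.
\end{Harding}

Here the extension depends on $\kappa$. Our main result gives full completeness, and so answers the question.

\begin{theorem}\label{T:complete}
Let $K$ be a lattice.
\begin{enumerate}
\item There is an embedding of $K$ into a simple, complete, uniquely complemented lattice $L$ that preserves all existing joins and meets of nonempty subsets.
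\item If $K$ is bounded, $0\neq1$, and $K$ is at most uniquely complemented, then $K$ is a \zu-sublattice of a simple, complete, uniquely complemented lattice~$L$.
\end{enumerate}
In both cases, $L$ can be chosen with at most $2^{|K|+\aleph_0}$ elements.
\end{theorem}

In particular, there is a nondistributive, complete, uniquely complemented lattice with at most $2^{\aleph_0}$ elements. No axioms beyond ZFC are used.

We then join the two lines, by proving analogues of the results of \cite{GLW} for unique complements.

\begin{theorem}\label{T:cpe}
Every congruence-finite lattice $K$ has a uniquely complemented congruence-preserving extension $L$. If $\Con K$ is Boolean, then $L$ can be chosen complete.
\end{theorem}

\begin{theorem}\label{T:count}
Let $D$ be a distributive algebraic lattice with at most countably many compact elements. Then $D\cong\Con L$ for some uniquely complemented lattice $L$ if and only if the unit of $D$ is compact.
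\end{theorem}

As in \cite{Di45,CG69,Ha08}, we adjoin complements as freely as we can and iterate, and as in \cite{CG69} we follow a new element through its best upper and lower bounds in the old lattice. At limit steps we take MacNeille completions. They make the construction close off: a countable reflection argument shows that the union of the tower is already complete. They also create no new complementary pairs, because in our tower a nonzero element lies below only finitely many of the adjoined generators.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation}
In a uniquely complemented lattice, $x'$ is the complement of $x$. The one-element lattice counts as uniquely complemented. For a lattice $K$, we write $K^\circ$ for $K$ with a new zero and a new unit added, and $\Conc K$ for the join-semilattice of compact congruences of $K$. An extension $L$ of $K$ is \emph{congruence-preserving} if restriction is a bijection from $\Con L$ to $\Con K$.

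\subsection{Projections and completions}\label{S:proj}
Let $L$ be a sublattice of $M$ and let $x\in M$. The \emph{upper projection} of $x$ to $L$ is the least element of $L$ above $x$, if there is one. The \emph{lower projection} is defined dually. If every $x\in M$ has both projections, then the inclusion of $L$ in $M$ preserves all existing joins and meets, and the upper projection map preserves all existing joins. Both projections exist if $L$ is a complete sublattice of a complete lattice $M$. (Complete sublattices contain the bounds.)

We write $\widehat P$ for the MacNeille completion of a lattice $P$. Each element of $\widehat P$ is both a join and a meet of elements of $P$, and the inclusion of $P$ in $\widehat P$ preserves all existing joins and meets.

\subsection{Bases}
A \emph{base} is a pair $\vv{K,L_0}$, where $L_0$ is a complete lattice with $0\neq1$ and $K$ is a \zu-sublattice of $L_0$, such that:
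\begin{itemize}
\item[(B1)] $K$ is at most uniquely complemented.
\item[(B2)] Each element of $K$ is compact and dually compact in $L_0$.
\item[(B3)] If $x\wedge y=0$ in $L_0$, then there are $a\geq x$ and $b\geq y$ in $K$ with $a\wedge b=0$; and dually.
\end{itemize}

For an infinite cardinal $\mu$, call a lattice \emph{$\mu$-short} if it has at most $2^\mu$ elements and each isotone sequence of length $\mu^+$ in it is eventually constant. In a $\mu$-short complete lattice, every set has a subset of size at most $\mu$ with the same join.

\begin{lemma}\label{L:base}
Let $K$ be a lattice and put $\mu=|K|+\aleph_0$.
\begin{enumerate}
\item The lattice $L_0=(\widehat K)^\circ$ is $\mu$-short, and $\vv{\set{0,1},L_0}$ is a base.
\item If $K$ is at most uniquely complemented and $0\neq1$, then there is a base $\vv{K,L_0}$ with $L_0$ $\mu$-short.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An element of $\widehat K$ is determined by the set of elements of $K$ below it, so $L_0$ is $\mu$-short. In $L_0$, a join is $1$ only if one of its terms is $1$, and dually. This gives (B2) and (B3).

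(2) Let $L_0$ consist of the pairs $\vv{I,F}$, where $I$ is an ideal of $K$, $F$ is a filter of $K$, and $a\leq b$ for all $a\in I$ and $b\in F$. Order the ideals by inclusion and the filters by reverse inclusion. Then $L_0$ is a $\mu$-short complete lattice, in which
\[
\bigvee_i\vv{I_i,F_i}=\Bigl\langle\bigvee_iI_i,\bigcap_iF_i\Bigr\rangle,
\qquad
\bigwedge_i\vv{I_i,F_i}=\Bigl\langle\bigcap_iI_i,\bigvee_iF_i\Bigr\rangle.
\]
Identify $a\in K$ with the pair consisting of its principal ideal and its principal filter. Then $a\leq\vv{I,F}$ if{f} $a\in I$, and $\vv{I,F}\leq a$ if{f} $a\in F$. Hence (B2) holds. If $\vv{I,F}\wedge\vv{J,G}=0$, then $0\in F\vee G$, so $a\wedge b=0$ for some $a\in F$ and $b\in G$. This and its dual give (B3).
\end{proof}

We claim no novelty for the completion in (2). Completions that keep complements unique are also the basis of \cite{Ha08}.

\subsection{A test for least congruences}

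\begin{lemma}\label{L:least}
Let $L$ be a uniquely complemented lattice and let $\Phi\in\Con L$. Assume that whenever $a\neq0$, $x<y<1$, and $x\equiv y\pmod\Phi$, there is $t\in L$ with
\[
t\wedge y\leq x\quad\text{and}\quad t\vee a\geq y.
\]
Then every nonzero congruence $\Theta$ of $L$ contains $\Phi$.
\end{lemma}

\begin{proof}
Choose $u<v$ with $u\equiv v\pmod\Theta$ and put $a=v\wedge u'$. Then $a\equiv0\pmod\Theta$. Also $a\neq0$, since otherwise $u$ and $v$ would both be complements of $u'$.

Let $x<y$ and $x\equiv y\pmod\Phi$. If $y<1$, then modulo $\Theta$ we have
\[
y=y\wedge(t\vee a)\equiv y\wedge t\leq x,
\]
so $x\equiv y\pmod\Theta$. If $0<x<y=1$, then $0<x'<1$ and $x'\equiv0\pmod\Phi$. By the first case $x'\equiv0\pmod\Theta$, whence $x\equiv1\pmod\Theta$. Finally, let $x=0$ and $y=1$. If $|L|=2$, there is nothing to prove. Otherwise, choose $c$ with $0<c<1$ and apply the first two cases to $0<c$ and $c<1$.
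\end{proof}

\section{Proving Theorem \ref{T:complete}}\label{S:complete}

\subsection{Adjoining generators}
Let $L$ be a bounded lattice with $0\neq1$. A \emph{rule} on $L$ is a quadruple $w=\vv{p_w,q_w,r_w,s_w}$ of elements of $L$ with $p_w\neq1$ and $r_w\neq0$. We regard $w$ also as a new element, called a \emph{generator}, which is to satisfy
\begin{equation}\label{E:rule}
w\wedge p_w\leq q_w\quad\text{and}\quad w\vee r_w\geq s_w.
\end{equation}

\begin{lemma}\label{L:step}
For each set $W$ of rules on $L$, there is a lattice $L[W]$ containing $L\cup W$, with the following properties.
\begin{enumerate}
\item $L$ is a \zu-sublattice of $L[W]$, and each $x\in L[W]$ has an upper projection $x^*$ and a lower projection $x_*$ to $L$. If $L$ is complete, then so is $L[W]$.
\item $W$ is an antichain. Each $w\in W$ satisfies $w_*=0$, $w^*=1$, and \eqref{E:rule}. If $s_w\leq p_w$, then $w\vee p_w\neq1$.
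\item The set $U(x)=\setm{w\in W}{x\leq w}$ is finite if $x\neq0$, and the set $V(x)=\setm{w\in W}{w\leq x}$ is finite if $x\neq1$. Each $x$ is determined by $x^*$, $x_*$, $U(x)$, and $V(x)$.
\item If $x\wedge y=0$ and $x^*\wedge y^*\neq0$, then, after interchanging $x$ and $y$ if necessary, there is $w\in W$ such that
\[
x\leq w,\qquad y^*\neq1,\qquad\text{and}\quad x=w\text{ implies }y\leq p_w.
\]
\item If $x\vee y=1$ and $x_*\vee y_*\neq1$, then, after interchanging $x$ and $y$ if necessary, there is $w\in W$ such that
\[
x\geq w,\qquad y_*\neq0,\qquad\text{and}\quad x=w\text{ implies }y\geq r_w.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ol A$ consist of the pair $\vv{0,W}$ and all pairs $\vv{a,U}$, where $a\in L-\set0$, $U$ is a finite subset of $W$, and
\begin{equation}\label{E:closed}
a\leq p_w\quad\text{implies that}\quad a\leq q_w,\qquad\text{for all }w\in U.
\end{equation}
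One should think of $\vv{a,U}$ as the formal meet $a\wedge\bigwedge U$. Put $\vv{a_1,U_1}\leq\vv{a_2,U_2}$ if $a_1\leq a_2$ and $U_1\supseteq U_2$. Joins in $\ol A$ are given by
\[
\bigvee_i\vv{a_i,U_i}=\Bigl\langle\bigvee_ia_i,\bigcap_iU_i\Bigr\rangle.
\]
This holds for finite families, and for all families if $L$ is complete.

The meet of two nonzero elements $\vv{a_1,U_1}$ and $\vv{a_2,U_2}$ is found as follows. Start with $e=a_1\wedge a_2$. As long as some $w\in U_1\cup U_2$ satisfies $e\leq p_w$ and $e\nleq q_w$, replace $e$ by $e\wedge q_w$. No rule is used twice, so the process stops. By \eqref{E:closed}, the first component of any common lower bound stays below $e$ throughout. Hence the meet is $\vv{e,U_1\cup U_2}$ if the final $e$ is nonzero, and $\vv{0,W}$ otherwise. So $\ol A$ is a lattice, and it is complete if $L$ is.

Dually, let $\ul A$ consist of the pair $[1,W]$ and all pairs $[b,V]$, where $b\in L-\set1$, $V$ is a finite subset of $W$, and $b\geq r_w$ implies that $b\geq s_w$, for all $w\in V$. We order $\ul A$ componentwise, using inclusion in the second component.

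Make the disjoint union $P=L\cup W$ a lattice by placing each $w\in W$ between $0$ and $1$, incomparable with all other elements. For $z\in P$, define $\ol z\in\ol A$ and $\ul z\in\ul A$ by
\begin{align*}
\ol0&=\vv{0,W},&\ol a&=\vv{a,\varnothing}\quad(a\in L-\set0),&\ol w&=\vv{1,\set w}\quad(w\in W),\\
\ul1&=[1,W],&\ul a&=[a,\varnothing]\quad(a\in L-\set1),&\ul w&=[0,\set w]\quad(w\in W).
\end{align*}
Here $\ol w\in\ol A$ because $p_w\neq1$, and $\ul w\in\ul A$ because $r_w\neq0$. Both maps are order embeddings. The map $z\mapsto\ol z$ preserves finite joins, and all joins if $L$ is complete. The map $z\mapsto\ul z$ does the same for meets. Now define
\[
L[W]=\setm{\vv{\lambda,\upsilon}\in\ul A\times\ol A}
{\lambda\leq\ul z\text{ and }\ol z\leq\upsilon,\text{ for some }z\in P}.
\]
If the elements $z_i$ witness that a family of pairs lies in $L[W]$, then $\bigvee z_i$ is a witness for its join and $\bigwedge z_i$ for its meet. So $L[W]$ is a sublattice of $\ul A\times\ol A$, and a complete one if $L$ is complete. We identify $z\in P$ with $\vv{\ul z,\ol z}$. This makes $L$ a \zu-sublattice and $W$ an antichain.

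Let $x=\vv{\lambda,\upsilon}\in L[W]$, with witness $z$, and let $y\in P$. If $\upsilon\leq\ol y$, then $z\leq y$ in $P$, and so $\lambda\leq\ul y$. Therefore, $x\leq y$ if{f} $\upsilon\leq\ol y$. Dually, $y\leq x$ if{f} $\ul y\leq\lambda$. It follows that the projections of $x$ exist, and that
\[
\upsilon=\vv{x^*,U(x)},\qquad\lambda=[x_*,V(x)].
\]
This proves (1) and (3), and shows that $w_*=0$ and $w^*=1$. The description of meets in $\ol A$ gives $(w\wedge p_w)^*\leq q_w$. Its dual gives $(w\vee r_w)_*\geq s_w$, and also $(w\vee p_w)_*=p_w\neq1$ when $s_w\leq p_w$. This proves (2).

Under the hypothesis of (4), the process that computes $(x\wedge y)^*$ starts at $x^*\wedge y^*\neq0$ and ends at $0$. So it has a first step, that is, there is $w\in U(x)\cup U(y)$ with
\[
x^*\wedge y^*\leq p_w\quad\text{and}\quad x^*\wedge y^*\nleq q_w.
\]
Say $w\in U(x)$. If $y^*=1$, then $\vv{x^*,U(x)}$ violates \eqref{E:closed}; so $y^*\neq1$. If $x=w$, then $x^*=1$, and so $y\leq y^*\leq p_w$. This proves (4), and (5) is dual.
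\end{proof}

We need two kinds of rules:
\begin{itemize}
\item the \emph{complement rules} $w_c=\vv{c,0,c,1}$, where $c\in L$ has no complement in $L$;
\item the \emph{link rules} $\vv{y,x,a,y}$, where $a\neq0$ and $x<y<1$.
\end{itemize}
Let $W(L)$ be the set of all rules of these two kinds. By \eqref{E:rule}, the generator $w_c$ is a complement of $c$, and a link rule supplies the element $t$ required in Lemma~\ref{L:least}.

\begin{lemma}\label{L:partner}
Let $w\in W(L)$, and let $y$ be a complement of $w$ in a \zu-extension of $L[W(L)]$. If $r_w\leq y\leq p_w$, then $w$ is a complement rule $w_c$, and $y=c$.
\end{lemma}

\begin{proof}
For a link rule, Lemma~\ref{L:step}(2) gives $w\vee y\leq w\vee p_w<1$. For $w=w_c$, we have $r_w=p_w=c$.
\end{proof}

\subsection{The tower}\label{S:tower}
Fix an infinite cardinal $\mu$ and a base $\vv{K,L_0}$ with $L_0$ $\mu$-short. Define complete lattices $L_\alpha$, for $\alpha<\mu^+$, by
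\[
L_{\alpha+1}=L_\alpha[W(L_\alpha)],
\]
and, for a limit ordinal $\beta$, by
\[
L_\beta=\widehat{P_\beta},\qquad\text{where }P_\beta=\bigcup_{\alpha<\beta}L_\alpha.
\]
Put
\[
L=\bigcup_{\alpha<\mu^+}L_\alpha.
\]
By Lemma~\ref{L:step}(1), Section~\ref{S:proj}, and induction on $\beta$, the lattice $L_\alpha$ is a complete sublattice of $L_\beta$ whenever $\alpha\leq\beta$. So all joins and meets of $L_\alpha$ are preserved in $L$. We write $x^{(\alpha)}$ for the upper projection of $x\in L$ to $L_\alpha$.

The generators adjoined in passing from $L_\alpha$ to $L_{\alpha+1}$ have \emph{level} $\alpha$, and $\lev w$ denotes the level of $w$. A link rule that recurs at a later level gives a new generator. Lemma~\ref{L:step}(2) yields:
\begin{itemize}
\item[(G)] A generator of level at least $\alpha$ is comparable with no element of $L_\alpha-\set{0,1}$.
\end{itemize}
Since the generators of one level form an antichain, it follows that \emph{any two distinct generators are incomparable}.

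\begin{lemma}\label{L:finite}
Each nonzero element of $L$ lies below only finitely many generators. Dually, each element other than $1$ lies above only finitely many generators.
\end{lemma}

\begin{proof}
Let $0\neq x\in L_\beta$; we use induction on $\beta$. By (G), every generator above $x$ has level less than $\beta$. This settles the case $\beta=0$. If $\beta=\alpha+1$, then only finitely many generators of level $\alpha$ lie above $x$, by Lemma~\ref{L:step}(3). Those of lower level belong to $L_\alpha$, so they lie above $x^{(\alpha)}$, and the induction hypothesis applies. If $\beta$ is a limit ordinal, then $x$ lies above a nonzero element of $P_\beta$, and again the induction hypothesis applies.
\end{proof}

\subsection{Uniqueness of complements}
We show that a zero meet in $L$ always has one of two causes. Let $x$, $y\in L$.
\begin{itemize}
\item The pair $\vv{x,y}$ is \emph{separated by $K$} if, for all $a$, $b\in K$ with $a\leq x^{(0)}$, $b\leq y^{(0)}$, and $a\vee b=1$, we have $x\leq a$, $y\leq b$, and $a\wedge b=0$.
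\item The pair $\vv{x,y}$ is \emph{separated by the generator $w$} if $x\leq w$, every generator below $y$ has level less than $\lev w$, and $x=w$ implies that $y\leq p_w$.
\end{itemize}
Each of these properties passes from a pair to all smaller pairs. The first is symmetric in $x$ and $y$. We define \emph{dually separated} pairs dually, with $r_w$ in place of $p_w$.

\begin{lemma}\label{L:sep}
Let $x$, $y\in L-\set0$ and $x\wedge y=0$. Then either $\vv{x,y}$ is separated by $K$, or one of $\vv{x,y}$ and $\vv{y,x}$ is separated by a generator. The dual statement also holds.
\end{lemma}

\begin{proof}
Let $x$, $y\in L_\beta$; we use induction on $\beta$. Note that $x$, $y\neq1$. So, by (G), all generators comparable with $x$ or $y$ have level less than $\beta$.

\emph{The case $\beta=0$.} By (B3), there are $a_1\geq x$ and $b_1\geq y$ in $K$ with $a_1\wedge b_1=0$. Let $a\leq x$ and $b\leq y$ in $K$ satisfy $a\vee b=1$. Then each of $a$, $a_1$ is a complement of each of $b$, $b_1$. By (B1), $a=a_1$ and $b=b_1$. So $\vv{x,y}$ is separated by $K$.

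\emph{The case $\beta=\alpha+1$.} If $x^{(\alpha)}\wedge y^{(\alpha)}=0$, apply the induction hypothesis to this larger pair. Otherwise, after a possible interchange of $x$ and $y$, Lemma~\ref{L:step}(4) gives a generator $w$ of level $\alpha$ such that $x\leq w$, $y^{(\alpha)}\neq1$, and $x=w$ implies that $y\leq p_w$. Since $y^{(\alpha)}\neq1$, no generator of level $\alpha$ lies below $y$. So $w$ separates $\vv{x,y}$.

\emph{The case of a limit ordinal $\beta$.} Let $I$ and $J$ be the sets of nonzero elements of $P_\beta$ below $x$ and $y$, respectively. They are nonempty and upward directed, with joins $x$ and $y$. Fix $\vv{u_0,v_0}\in I\times J$.

The induction hypothesis applies to every pair $\vv{u,v}\geq\vv{u_0,v_0}$ in $I\times J$. Thus $\vv{u,v}$ is separated by $K$, or $\vv{u,v}$ is separated by a generator above $u_0$, or $\vv{v,u}$ is separated by a generator above $v_0$. By Lemma~\ref{L:finite}, there are only finitely many such alternatives. Each of them defines a lower subset of $I\times J$, and these lower subsets cover $I\times J$. A directed set that is covered by finitely many lower subsets equals one of them. So a single alternative holds for all $\vv{u,v}\in I\times J$.

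Suppose that all these pairs are separated by $K$. Let $a$, $b\in K$ satisfy $a\leq x^{(0)}$, $b\leq y^{(0)}$, and $a\vee b=1$. We have
\[
x^{(0)}=\bigvee_{u\in I}u^{(0)},\qquad y^{(0)}=\bigvee_{v\in J}v^{(0)}.
\]
By (B2), $a\leq u^{(0)}$ and $b\leq v^{(0)}$ for all sufficiently large $\vv{u,v}\in I\times J$. For these pairs, $u\leq a$, $v\leq b$, and $a\wedge b=0$. Taking joins, we obtain $x\leq a$ and $y\leq b$. So $\vv{x,y}$ is separated by $K$.

Otherwise, by symmetry, we may assume that one generator $w$ separates all $\vv{u,v}\in I\times J$. Then $x=\bigvee I\leq w$. A generator below $y$ has level less than $\beta$, so it belongs to $J$, and hence its level is less than $\lev w$. Likewise $w\in P_\beta$. So if $x=w$, then $w\in I$, whence $v\leq p_w$ for all $v\in J$, that is, $y\leq p_w$. Thus $w$ separates $\vv{x,y}$.

The dual statement has the dual proof, with Lemma~\ref{L:step}(5) in place of Lemma~\ref{L:step}(4).
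\end{proof}

\begin{lemma}\label{L:unique}
The lattice $L$ is uniquely complemented.
\end{lemma}

\begin{proof}
Every element of $L_\alpha$ has a complement in $L_{\alpha+1}$. We claim that a complementary pair $\set{x,y}$ of $L$ either lies in $K$ or has the form $\set{c,w_c}$. We may assume that $x$, $y\notin\set{0,1}$, so that both parts of Lemma~\ref{L:sep} apply.

Suppose first that $\vv{x,y}$ is separated by $K$. Since $x^{(0)}\vee y^{(0)}=1$, condition (B3) gives $a\leq x^{(0)}$ and $b\leq y^{(0)}$ in $K$ with $a\vee b=1$. Hence $x\leq a$, $y\leq b$, and $a\wedge b=0$. In particular, $a$, $b\notin\set{0,1}$, so by (G) no generator lies below $x$ or $y$. Therefore, $\vv{x,y}$ is dually separated by $K$. The dual of the argument just given produces $a_1\leq x$ and $b_1\leq y$ in $K$ with $a_1\vee b_1=1$. By (B1), $a_1=a$ and $b_1=b$, and so $x$, $y\in K$. Dually, $x$, $y\in K$ if $\vv{x,y}$ is dually separated by $K$.

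In the remaining case, we may assume that a generator $w$ separates $\vv{x,y}$, and that a generator $v$ dually separates $\vv{x,y}$ or $\vv{y,x}$. If $v$ dually separates $\vv{y,x}$, then $v\leq y$ gives $\lev v<\lev w$, while $w\geq x$ gives $\lev w<\lev v$. This is impossible. So $v$ dually separates $\vv{x,y}$, and $v\leq x\leq w$. Distinct generators are incomparable, hence $v=x=w$. It follows that $r_w\leq y\leq p_w$, and Lemma~\ref{L:partner} proves the claim.

It remains to see that two distinct complementary pairs are disjoint. If both lie in $K$, this is (B1). Otherwise, name them so that the first is $\set{c,w_c}$, with $\alpha=\lev w_c$ as large as possible. If the second pair comes from another complement rule of level $\alpha$, then the two are clearly disjoint. If not, the second pair lies in $L_\alpha$. It does not contain $w_c$, since $w_c\notin L_\alpha$. It does not contain $c$, since $c$ has no complement in $L_\alpha$.
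\end{proof}

\subsection{Completeness}

\begin{lemma}\label{L:short}
Each $L_\beta$, for $\beta<\mu^+$, is $\mu$-short.
\end{lemma}

\begin{proof}
We use induction on $\beta$. Let $\beta=\alpha+1$. Lemma~\ref{L:step}(3) gives $|L_\beta|\leq2^\mu$. Consider an isotone sequence $(x_\xi\mid\xi<\mu^+)$ in $L_\beta$. We may assume that none of its terms is $0$ or $1$. The upper and lower projections of the $x_\xi$ to $L_\alpha$ are eventually constant. The finite sets $U(x_\xi)$ decrease and the finite sets $V(x_\xi)$ increase. As $\mu^+$ has uncountable cofinality, these are eventually constant too. By Lemma~\ref{L:step}(3), so is $x_\xi$.

Let $\beta$ be a limit ordinal. Each $x\in L_\beta$ is a meet of elements of $P_\beta$, so
\[
x=\bigwedge_{\alpha<\beta}x^{(\alpha)}.
\]
Since $|\beta|\leq\mu$, we get $|L_\beta|\leq(2^\mu)^\mu=2^\mu$. For an isotone sequence $(x_\xi\mid\xi<\mu^+)$, each of the at most $\mu$ sequences $(x_\xi^{(\alpha)}\mid\xi<\mu^+)$ is eventually constant. As $\mu^+$ is regular, they are all constant from one point on, and then so is $x_\xi$.
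\end{proof}

\begin{lemma}\label{L:complete}
The lattice $L$ is complete.
\end{lemma}

\begin{proof}
Let $X\subseteq L$. We choose ordinals $\alpha_0<\alpha_1<\cdots$ below $\mu^+$ and sets $X_n\subseteq X$, starting with $\alpha_0=0$. Given $\alpha_n$, Lemma~\ref{L:short} provides $X_n\subseteq X$ with $|X_n|\leq\mu$ and
\begin{equation}\label{E:reflect}
\bigvee_{x\in X_n}x^{(\alpha_n)}=\bigvee_{x\in X}x^{(\alpha_n)}\quad\text{in }L_{\alpha_n}.
\end{equation}
Then choose $\alpha_{n+1}>\alpha_n$ with $X_n\subseteq L_{\alpha_{n+1}}$.

The supremum $\delta$ of the $\alpha_n$ is a limit ordinal below $\mu^+$. Let $s$ be the join of $\bigcup_nX_n$ in $L_\delta$. It is also the join of this set in $L$, so every upper bound of $X$ lies above $s$.

Let $b\in P_\delta$ and $b\geq s$; say $b\in L_{\alpha_n}$. Then $b\geq x^{(\alpha_n)}$ for all $x\in X_n$. By \eqref{E:reflect}, $b$ is an upper bound of $X$. Since $L_\delta=\widehat{P_\delta}$, the element $s$ is the meet of all such $b$ in $L_\delta$, and therefore in $L$. So $s$ is itself an upper bound of $X$, and $s=\bigvee X$.
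\end{proof}

\subsection{End of the proof}
By Lemmas \ref{L:unique} and \ref{L:complete}, the lattice $L$ is complete and uniquely complemented. It contains $L_0$ as a complete sublattice, and $|L|\leq2^\mu$ by Lemma~\ref{L:short}. Any three elements $a\neq0$ and $x<y<1$ of $L$ lie in some $L_\alpha$, where they form a link rule. So Lemma~\ref{L:least} applies to the largest congruence, and $L$ is simple.

Applying this to the two bases of Lemma~\ref{L:base}, we obtain the two parts of Theorem~\ref{T:complete}.

\section{Proving Theorem \ref{T:cpe}}\label{S:cpe}

\subsection{Adding a least congruence}
We first record the one-step form of Lemma~\ref{L:unique}, which needs no completeness.

\begin{lemma}\label{L:onestep}
If $L$ is at most uniquely complemented and $0\neq1$, then $L[W(L)]$ is at most uniquely complemented.
\end{lemma}

\begin{proof}
It suffices to show that each complementary pair $\set{x,y}$ either lies in $L$ or has the form $\set{c,w_c}$. We may assume that $x$, $y\notin\set{0,1}$.

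If $x^*\wedge y^*=0$ and $x_*\vee y_*=1$, then each of $x_*$, $x^*$ is a complement of each of $y_*$, $y^*$. So $x_*=x^*$ and $y_*=y^*$, that is, $x$, $y\in L$.

Suppose that $x^*\wedge y^*\neq0$, and take $w$ as in Lemma~\ref{L:step}(4), so that $x\leq w$ and $y^*\neq1$. Then $x_*=0$, and so $x_*\vee y_*=y_*\neq1$. Thus Lemma~\ref{L:step}(5) applies. The generator it provides cannot lie below $y$, since $y^*\neq1$. So it lies below $x$, and it equals both $x$ and $w$. Hence $r_w\leq y\leq p_w$. If $x_*\vee y_*\neq1$, the dual argument leads to the same conclusion. Now apply Lemma~\ref{L:partner}.
\end{proof}

\begin{lemma}\label{L:mono}
Let $K$ be an at most uniquely complemented lattice with $0\neq1$, let $C$ be a uniquely complemented lattice, and let $f\colon K\to C$ be a \zu-homomorphism. Then $K$ is a \zu-sublattice of a uniquely complemented lattice $E$, and $f$ extends to a surjective homomorphism $g\colon E\to C$ whose kernel is the least nonzero congruence of $E$.
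\end{lemma}

\begin{proof}
Put $E_0=K$ and $g_0=f$. Given $g_n\colon E_n\to C$, put
\[
E_{n+1}=E_n[W(E_n)]\times C,
\]
and let $g_{n+1}$ be the second projection. Identify $x\in E_n$ with $\vv{x,g_n(x)}$, so that $g_{n+1}$ extends $g_n$. Let $E$ and $g$ be the unions of the $E_n$ and of the $g_n$. Already $g_1$ is surjective and has a nonzero kernel.

By Lemma~\ref{L:onestep}, all the $E_n$ are at most uniquely complemented. If $c\in E_n$ has no complement in $E_n$, then $\vv{w_c,g(c)'}$ is a complement of $c$ in $E_{n+1}$. So $E$ is uniquely complemented.

Let $a\neq0$ and $x<y<1$ in $E_n$, with $g(x)=g(y)$. Let $w$ be the link rule $\vv{y,x,a,y}$ and put $t=\vv{w,g(x)}\in E_{n+1}$. The inequalities $t\wedge y\leq x$ and $t\vee a\geq y$ hold in both coordinates. By Lemma~\ref{L:least}, every nonzero congruence of $E$ contains $\ker g$.
\end{proof}

\subsection{Prescribing the congruence lattice}
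The next result plays the part that congruence amalgamation plays in \cite{GLW}. We use the following elementary fact. If $u\wedge v=0$ in a bounded distributive lattice $D$, then $d\mapsto\vv{d\vee u,d\vee v}$ is an isomorphism
\begin{equation}\label{E:pull}
D\cong\setm{\vv{d_1,d_2}\in[u,1]\times[v,1]}{d_1\vee v=d_2\vee u},
\end{equation}
with inverse $\vv{d_1,d_2}\mapsto d_1\wedge d_2$.

\begin{proposition}\label{P:realize}
Let $K$ be a bounded lattice, let $D$ be a finite distributive lattice, and let $d\mapsto\Theta_d$ be a meet-homomorphism from $D$ to $\Con K$. Assume that each $K/\Theta_d$ is at most uniquely complemented, and has one element if{f} $d=1$.

Then there are a lattice $L$ all of whose quotients are uniquely complemented, a \zu-homomorphism $\varphi\colon K\to L$, and an isomorphism $d\mapsto\Gamma_d$ from $D$ onto $\Con L$, such that $\Theta_d$ is the inverse image of $\Gamma_d$ under $\varphi$, for all $d\in D$.
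\end{proposition}

\begin{proof}
We use induction on $|D|$. For $|D|=1$, take the one-element lattice. Otherwise, let $p$ be an atom of $D$, and let $m$ be the largest element of $D$ not above~$p$. Then
\[
p\wedge m=0\quad\text{and}\quad[m,1]=\set m\cup[p\vee m,1].
\]
The induction hypothesis for $[p,1]$ gives a lattice $B$, a homomorphism $\varphi_B\colon K\to B$, and congruences $\Gamma^B_d$ of $B$, for $d\geq p$. Put $C=B/\Gamma^B_{p\vee m}$, and let $h\colon B\to C$ be the quotient map. Then $C$ is uniquely complemented and $\Con C\cong[p\vee m,1]$.

The kernel $\Theta_{p\vee m}$ of $h\circ\varphi_B$ contains $\Theta_m$. So we may apply Lemma~\ref{L:mono} to the induced map $K/\Theta_m\to C$. We obtain $g\colon E\to C$ and a homomorphism $\varphi_E\colon K\to E$ with kernel $\Theta_m$, such that $g\circ\varphi_E=h\circ\varphi_B$. Let $\Gamma^E_m$ be the zero congruence of $E$. For $d\geq p\vee m$, let $\Gamma^E_d$ be the inverse image under $g$ of the congruence of $C$ that corresponds to $d$. Then $d\mapsto\Gamma^E_d$ is an isomorphism from $[m,1]$ onto $\Con E$, and $\Gamma^E_d$ has inverse image $\Theta_d$ in $K$. Every proper quotient of $E$ is a quotient of $B$, so all quotients of $E$ are uniquely complemented.

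Define
\[
L=\setm{\vv{b,e}\in B\times E}{h(b)=g(e)},\qquad
\varphi(x)=\vv{\varphi_B(x),\varphi_E(x)}.
\]
Both projections of $L$ are surjective, and their kernels meet to zero. Their kernels join to the kernel of the map $L\to C$: if $\vv{b,e}$ and $\vv{b_1,e_1}$ have the same image in $C$, then $\vv{b,e_1}\in L$. Apply \eqref{E:pull} both to $\Con L$, with these two kernels, and to $D$, with $p$ and $m$. We obtain an isomorphism $d\mapsto\Gamma_d$ from $D$ onto $\Con L$, where $\Gamma_d$ is the restriction of $\Gamma^B_{d\vee p}\times\Gamma^E_{d\vee m}$ to $L$. The inverse image of $\Gamma_d$ under $\varphi$ is
\[
\Theta_{d\vee p}\wedge\Theta_{d\vee m}=\Theta_d.
\]

If $\vv{b,e}\in L$, then $h(b')=g(e')$, because $C$ is uniquely complemented. So $L$ is complemented, and hence so is each $L/\Gamma_d$. Finally, $L/\Gamma_d$ is a \zu-sublattice of the uniquely complemented lattice $(B/\Gamma^B_{d\vee p})\times(E/\Gamma^E_{d\vee m})$, so its complements are unique.
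\end{proof}

\subsection{End of the proof}
Let $K$ be congruence-finite. We may assume that $|K|\geq2$. Put $D=\Con K$. For $d\in D-\set1$, let $\Theta_d$ be the congruence of $K^\circ$ whose classes are the classes of $d$ and the two singletons $\set0$ and $\set1$. Let $\Theta_1$ be the largest congruence of $K^\circ$. The map $d\mapsto\Theta_d$ preserves meets. For $d\neq1$, the only complementary pair of $K^\circ/\Theta_d\cong(K/d)^\circ$ is $\set{0,1}$.

So Proposition~\ref{P:realize} applies to $K^\circ$. The resulting map $\varphi$ is an embedding, since $\Theta_0$ is the zero congruence. Each $\Gamma_d$ restricts to $d$ on $K$. Thus $L$ is a congruence-preserving extension of $K$.

Now assume that $\Con K$ is Boolean, with dual atoms $\Phi_1$, \dots, $\Phi_n$. By Theorem~\ref{T:complete}, each $K/\Phi_i$ embeds into a simple, complete, uniquely complemented lattice $M_i$. Then $K$ embeds into the complete, uniquely complemented lattice $M_1\times\dots\times M_n$. The congruences of this product are the meets of the projection kernels, and they restrict bijectively to the meets of the $\Phi_i$. This proves Theorem~\ref{T:cpe}.

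\section{Proving Theorem \ref{T:count}}\label{S:count}

The largest congruence of a bounded lattice is generated by the pair $\vv{0,1}$, so the condition is necessary.

Conversely, let $S$ be the join-semilattice of compact elements of $D$, and assume that $1\in S$. We may assume that $0\neq1$. By P. Pudl\'ak \cite{Pu85}, each finite subset of a distributive $\set{\vee,0}$-semilattice lies in a finite distributive $\set{\vee,0}$-subsemilattice. Hence $S$ is the union of a chain
\[
\set{0,1}=D_0\subseteq D_1\subseteq\cdots
\]
of finite distributive $\set{\vee,0}$-subsemilattices.

We construct a chain of \zu-extensions $L_0\subseteq L_1\subseteq\cdots$, and isomorphisms $d\mapsto\Gamma^n_d$ from $D_n$ onto $\Con L_n$, such that all quotients of each $L_n$ are uniquely complemented. Let $L_0$ be the two-element lattice.

Suppose that $L_n$ is given. For $d\in D_{n+1}$, let $d^\flat$ be the largest element of $D_n$ below $d$. The map $d\mapsto d^\flat$ preserves meets, and $d^\flat=1$ if{f} $d=1$. So Proposition~\ref{P:realize} applies to $L_n$ and $D_{n+1}$, with $\Theta_d=\Gamma^n_{d^\flat}$. It gives $L_{n+1}$, the congruences $\Gamma^{n+1}_d$, and a map $L_n\to L_{n+1}$. This map is an embedding because $0^\flat=0$, and we treat it as an inclusion. For $e\in D_n$ and $d\in D_{n+1}$, we have
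\[
\Gamma^n_e\subseteq\Gamma^{n+1}_d\quad\text{if{f}}\quad e\leq d^\flat\quad\text{if{f}}\quad e\leq d.
\]
So $\Gamma^n_e$ generates $\Gamma^{n+1}_e$ in $L_{n+1}$. In other words, the induced map $\Con L_n\to\Con L_{n+1}$ corresponds to the inclusion $D_n\subseteq D_{n+1}$.

The union $L$ of the $L_n$ is uniquely complemented. Since the functor $\Conc$ preserves direct limits, $\Conc L\cong S$. Therefore, $\Con L\cong D$.

\section{Discussion}\label{S:disc}

\subsection{Theorem \ref{T:complete}}
Part (1) preserves nonempty joins and meets, and part (2) preserves the bounds. Harding's Theorem preserves both, but gives only $\kappa$-completeness. Our proof does not combine the two, because condition (B2) usually fails for $L_0=K$.

\begin{problem}
Is every complete, at most uniquely complemented lattice a complete sublattice of a complete uniquely complemented lattice?
\end{problem}

\subsection{Theorem \ref{T:cpe}}
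We obtain a complete extension only when $\Con K$ is Boolean. The following observation shows what further examples would have to look like.

\begin{proposition}
Let $L$ be a complete, uniquely complemented lattice, and let $\Theta$ be a congruence whose classes are closed under nonempty joins and meets. Then $\Theta$ is the kernel of a projection onto a direct factor of $L$.
\end{proposition}

\begin{proof}
Let $z$ be the largest element congruent to $0$. If $y<x$ and $y\equiv x$, then, as in the proof of Lemma~\ref{L:least},
\[
0\neq x\wedge y'\leq z.
\]
So $\Theta$ is trivial on $[0,z']$, and $z'$ is the least element congruent to $1$.

For $x\in L$, put $y=(x\wedge z)\vee(x\wedge z')$. Then $y\leq x$ and $y\equiv x$. If $y<x$, then $0\neq x\wedge y'\leq x\wedge z\leq y$, which is absurd. Hence $x=(x\wedge z)\vee(x\wedge z')$, and dually, $x=(x\vee z)\wedge(x\vee z')$. The first identity shows that $x\mapsto\vv{x\wedge z,x\wedge z'}$ is an order embedding of $L$ into $[0,z]\times[0,z']$. The second shows that it sends $a\vee b$ to $\vv{a,b}$, for $a\leq z$ and $b\leq z'$. So it is an isomorphism, and $\Theta$ is the kernel of the second projection.
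\end{proof}

Thus a complete example with a non-Boolean congruence lattice must have a congruence that is not complete.

\begin{problem}
Is every finite distributive lattice the congruence lattice of a complete uniquely complemented lattice? In particular, is the three-element chain?
\end{problem}

\subsection{Theorem \ref{T:count}}
Some bound on the number of compact elements is needed, since the counterexample of \cite{We07} has a compact unit. The method of \cite{GLW} reaches $\aleph_1$ by amalgamating two lattices at a time along a $2$-ladder. Proposition~\ref{P:realize} extends only one lattice at a time, and we have not proved a version for two.

\begin{problem}
Does Theorem~\ref{T:count} hold for distributive algebraic lattices with $\aleph_1$ compact elements?
\end{problem}

\end{document}
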